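\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The H\"older exponent for the porous medium equation]{On the optimal H\"older exponent for the porous medium equation in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in the plane the pressure of every nonnegative solution of $u_t=\Delta u^m$ is H\"older continuous with exponent $\sqrt{2/(m+1)}$, for all $m>1$. For $m=2$ we reach the exponent $0.822$, while the focusing solution of Aronson-Graveleau, whose exponent is numerically $0.832$, gives an upper bound. For $1<m<3$ we show that the exponent $2/(m+1)$ holds for all solutions if and only if the dimension is at most three. The proofs use a family of weighted gradient integrals which decrease along the flow.
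\end{abstract}

\maketitle

\section{Introduction}

Fix $m>1$. The density $u(x,t)\ge0$ of a gas in a porous medium evolves by the porous medium equation (PME)
\begin{equation}\label{PME}
\frac{\partial u}{\partial t}=\Delta(u^m),\qquad x\in\mathbb R^n.
\end{equation}
Where $u$ is positive, the \emph{pressure} $v=\frac m{m-1}u^{m-1}$ is smooth and solves
\begin{equation}\label{PME2}
\frac{\partial v}{\partial t}=a\,v\Delta v+|\nabla v|^2,\qquad a:=m-1.
\end{equation}
The values $m=2$, $m=2.4$ and $m=4$ describe respectively groundwater or isothermal gas flow, adiabatic flow of air, and viscous gravity currents.

One reason to look for properties preserved by \eqref{PME2} is that they yield regularity. Daskalopoulos-Hamilton-Lee \cite{DHL} proved that concavity of $\sqrt v$ is preserved, and deduced smoothness for all time. Chau-Weinkove \cite{CW} showed that no other power in $[0,1]$ has this property. Recently Liu-Wang-Zhou \cite{LWZ} obtained smoothness for all time assuming only a convex initial support and a weak nondegeneracy condition.

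Without a geometric hypothesis, the support can have holes which close in finite time. The pressure is still H\"older continuous \cite{CF}, and for $n=1$ it is Lipschitz \cite{A}. For $n\ge2$, however, the focusing solution of Aronson-Graveleau \cite{AG} has pressure $c|x|^{\ve^*}$ at the moment its hole closes, where $\ve^*=\ve^*(m,n)<1$ is determined by a nonlinear eigenvalue problem. It is a long-standing problem to find the best H\"older exponent for general solutions (see \cite[Chapter 19]{V}). This exponent also enters as an unknown parameter in the regularity theory of related equations \cite{AMU}.

To be precise, write $Q_r=B_r\times(-r,0)$, where $B_r$ is the ball of radius $r$ about the origin. Call $\ve\in(0,1]$ a \emph{valid exponent} if there is a constant $C$ such that every solution in $Q_1$ with $0\le v\le1$ satisfies
$$|v(x,t)-v(y,t)|\le C|x-y|^{\ve}\qquad\text{for }(x,t),(y,t)\in Q_{1/2}.$$
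Let $\ve(m,n)$ be the supremum of the valid exponents. Then $\ve(m,n)\le\ve^*(m,n)$, and it is natural to conjecture that equality holds.

Lower bounds have come from the maximum principle. The Bernstein estimates for powers of the pressure (see David-Santambrogio \cite{DS} and the references there) require $(n-1)(m-1)^2\le1$. This excludes every $m\ge2$ when $n=3$ and every $m>2$ when $n=2$. The borderline case $m=n=2$ corresponds to the exponent $2/3$. For general $m$ and $n$, Sun-Yang \cite{SY} recently proved a local gradient bound for some power of $u$.

Our first result covers the plane, for every $m$.

\begin{theorem}\label{plane}
Let $n=2$ and $m>1$. Then $\sqrt{2/(m+1)}$ is a valid exponent, and
$$\sqrt{\frac2{m+1}}\ \le\ \ve(m,2)\ \le\ \ve^*(m,2)\ \le\ 2-\sqrt{\frac{2m}{m+1}}.$$
\end{theorem}

Our second result is sharp with respect to the dimension.

\begin{theorem}\label{space}
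Let $1<m<3$. Then $2/(m+1)$ is a valid exponent if and only if $n\le3$.
\end{theorem}

For individual values of $m$ our method gives a little more. We prove the bounds in the third and fourth columns below. The last column contains known numerical values (see \cite{AG,BAA}) and is not used in any proof.
\begin{equation}\label{table}
\begin{array}{cc|cc|c}
n&m&\ve(m,n)\ge&\ve^*(m,n)\le&\ve^*(m,n)\approx\\ \hline
2&2&0.822&0.846&0.832\\
2&3&0.714&0.776&0.744\\
2&4&0.640&0.736&0.688\\
3&2&0.681&0.710&
\end{array}
\end{equation}
Thus for $m=n=2$ no solution, however asymmetric or far from self-similar, has an exponent more than about $0.01$ below that of radial focusing. We do not prove the conjecture $\ve(m,n)=\ve^*(m,n)$, and for large $m$ the two bounds in Theorem \ref{plane} are far apart.

The lower bounds come from a property which the flow preserves for arbitrary shapes of the support. Let $n\ge2$ and $\tau=(n-2)/(n-1)$. For $j>0$, $k>n$ and $G>0$, put
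\begin{align*}
A_0&=j(1-G)-\tau Gj^2/k,\\
A_1&=G(k+1-j)+2\tau Gj(k+1)/k-2-aj,\\
A_2&=2a+G(k+1)-\tau G(k+1)^2/k.
\end{align*}
We call $(j,k,G)$ \emph{admissible} if
\begin{gather}
k^2(a-G)^2<4a(k-1)(a-\tau G),\label{c1}\\
A_0>0\quad\text{and}\quad A_1^2<4A_0A_2.\label{c2}
\end{gather}

\begin{theorem}\label{general}
Let $(j,k,G)$ be admissible and set $\ve=(k-n)/(k+j)$.
\begin{enumerate}
\item[(i)] If the initial pressure $v_0$ has compact support and $v_0^{1+j/k}\in W^{1,k}(\mathbb R^n)$, then $\int_{\mathbb R^n}|\nabla v^{1+j/k}|^k\,dx$ is nonincreasing in time.
\item[(ii)] Every solution in $Q_1$ with $0\le v\le1$ satisfies
$$\big|\nabla v^{1/\ve}\big|+\big|\partial_tv^{(2-\ve)/\ve}\big|\le C\qquad\text{a.e. in }Q_{1/2},$$
where $C$ depends only on $m,n,j,k,G$. In particular $\ve$ is a valid exponent, and $v$ is H\"older continuous in time with exponent $\ve/(2-\ve)$.
\end{enumerate}
\end{theorem}

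All of our lower bounds are obtained in the form (ii), which answers some qualitative questions. For $m=2$, the function $u^{3/2}$ is locally Lipschitz in space for every solution exactly when $n\le3$. In $\mathbb R^3$ the mass flux $\nabla u^m$ is locally bounded for $m\le1+\sqrt2$, a range which includes isothermal flow and adiabatic flow of air. In the plane the flux is locally bounded for $m\le3$, and need not be for $m\ge4$.

To prove Theorem \ref{general}, we add divergences to the evolution of $v^j|\nabla v|^k$ until what remains has a sign. The reduction of such problems to algebra goes back to J\"ungel-Matthes \cite{JM}. For $k=2$, related estimates appear in Alazard-Bresch \cite{AB} and David-Perthame \cite{DP}. Here we need $k>n$, and the first line of \eqref{table} uses $k=26$. The important point is to add Bochner's identity with a free coefficient $G$, and to split the Hessian along the level sets of $v$. This leaves a quadratic form in three variables, whose positivity reduces to \eqref{c1} and \eqref{c2}.

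The paper is organized as follows. Section \ref{prelim} recalls facts about weak solutions and the Graveleau solutions. Theorem \ref{general} is proved in Section \ref{gradient}. In Section \ref{triples} we exhibit admissible triples, and in Section \ref{upper} we bound $\ve^*$ from above. These are combined in Section \ref{final}.

\section{Preliminaries}\label{prelim}

\subsection{Solutions of the porous medium equation}\label{solutions}
By a solution in $Q_1$ we mean a continuous function $u\ge0$ satisfying \eqref{PME} in the sense of distributions. We use the following standard facts \cite{DK,V}.

On any cylinder compactly contained in $Q_1$, a solution $u$ is the decreasing limit of smooth positive solutions. These are obtained by solving \eqref{PME} with values $u+1/i$ on the parabolic boundary. Hence, after a slight rescaling, it suffices to prove interior estimates for smooth positive solutions, as long as the constants do not depend on a positive lower bound.

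Solutions with compactly supported initial data remain supported in a fixed ball on bounded time intervals. On a flat torus the flow is a contraction in $L^1$, and smooth positive data give smooth positive solutions.

Finally, if $\rho,M>0$ and $v$ solves \eqref{PME2}, then so does $M^{-1}v(\rho x,\rho^2t/M)$.

\subsection{The Graveleau solutions}\label{Grav}
Let $n\ge2$. By \cite{AG} (see also \cite{AA} and \cite[Section 4]{CW}) there are constants $\alpha^*\in(1,2)$ and $\gamma<0$, and a function $\varphi\in C^1([\gamma,0])$, with the following properties. The function $\varphi$ is smooth and positive on $(\gamma,0)$, and
$$\varphi(0)=\varphi(\gamma)=0,\qquad\varphi'(0)=-1,\qquad\varphi'(\gamma)>0.$$
If $\varphi$ is extended by zero to $(-\infty,\gamma)$, then for each $c>0$,
\begin{equation}\label{g}
g(x,t)=\frac{|x|^2}{-t}\,\varphi\big(ct|x|^{-\alpha^*}\big),\qquad t<0,
\end{equation}
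is the pressure of a solution. Put $\ve^*=2-\alpha^*$. We have $g(0,t)=0$, while $g(x,t)\to c|x|^{\ve^*}$ as $t\to0$. For small $c$ we also have $g\le1$ in $Q_1$. It follows that $\ve(m,n)\le\ve^*$.

\section{Weighted gradient integrals}\label{gradient}

In this section we prove Theorem \ref{general}. Fix an admissible triple, and note that $k>2$. We write $c,C$ for positive constants depending only on $m,n,j,k,G$. The main step is the following pointwise inequality.

\begin{lemma}\label{key}
Let $v$ be a smooth positive solution of \eqref{PME2}, and set
$$S=\frac{|\nabla v|^2}v,\qquad\mu=v^{j+1}|\nabla v|^{k-2}.$$
There is a $C^1$ vector field $W$, given by a fixed expression in $v$, $\nabla v$ and $\nabla^2v$, such that $|W|\le C\mu|\nabla v|(S+|\nabla^2v|)$ and
\begin{equation}\label{keyineq}
\partial_t\big(v^j|\nabla v|^k\big)\le\dv W-c\mu\big(S^2+|\nabla^2v|^2\big).
\end{equation}
\end{lemma}

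\begin{proof}
Define
$$W_0=kv^j|\nabla v|^{k-2}v_t\nabla v,\qquad W_1=v^j|\nabla v|^k\nabla v,\qquad W_2=\mu\big(\Delta v\,\nabla v-\nabla^2v\,\nabla v\big).$$
Since $k>2$, these fields are $C^1$. At a point where $\nabla v=0$ their divergences vanish, as do $\mu$ and the left side of \eqref{keyineq}. So we may compute at a point where $\nabla v\ne0$. Choose orthonormal coordinates with $e_1=\nabla v/|\nabla v|$ at that point, and write
$$\nabla^2v=\begin{pmatrix}X&b^{T}\\ b&H\end{pmatrix},\qquad Y=\operatorname{tr}H,\qquad\omega=\Delta v=X+Y.$$
Let $H^\circ$ be the trace-free part of $H$, so that $Y^2-|H|^2=\tau Y^2-|H^\circ|^2$.

Equation \eqref{PME2} reads $v_t=v(S+a\omega)$. Hence
\begin{equation}\label{e0}
\begin{split}
\partial_t\big(v^j|\nabla v|^k\big)&=\dv W_0+v_t\Big(jv^{j-1}|\nabla v|^k-k\dv\big(v^j|\nabla v|^{k-2}\nabla v\big)\Big)\\
&=\dv W_0-\mu(S+a\omega)\big((k-1)jS+k(k-2)X+k\omega\big).
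\end{split}
\end{equation}
Next,
\begin{equation}\label{e1}
\dv W_1=\mu SN,\qquad\text{where }N:=jS+kX+\omega.
\end{equation}
In the divergence of $W_2$ the third derivatives cancel, leaving
\begin{equation}\label{e2}
\begin{split}
\dv W_2&=\mu\Big((j+1)SY+(k-2)\big(\omega X-X^2-|b|^2\big)+\omega^2-|\nabla^2v|^2\Big)\\
&=\mu\Big(Y\big((j+1)S+kX+\tau Y\big)-k|b|^2-|H^\circ|^2\Big).
\end{split}
\end{equation}
Set $W=W_0-\lambda W_1-kGW_2$, for a constant $\lambda$ to be determined. Combining \eqref{e0}, \eqref{e1} and \eqref{e2},
\begin{equation}\label{e3}
\partial_t\big(v^j|\nabla v|^k\big)=\dv W-\mu\Big(F-\lambda SN+kG\big(k|b|^2+|H^\circ|^2\big)\Big),
\end{equation}
where $F$ is the quadratic form in $(S,X,Y)$ given by
$$F=(S+a\omega)\big((k-1)jS+k(k-2)X+k\omega\big)-kGY\big((j+1)S+kX+\tau Y\big).$$
Since $G>0$, it remains only to choose $\lambda$ so that $F-\lambda SN$ is positive definite on $\mathbb R^3$.

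On the plane $S=0$ we have
$$F=k\big(a(k-1)X^2+k(a-G)XY+(a-\tau G)Y^2\big),$$
which is positive definite by \eqref{c1}. On the plane $N=0$ we have $kX=-jS-\omega$ and $kY=jS+(k+1)\omega$, and therefore
\begin{align*}
F&=(S+a\omega)(jS+2\omega)-G\big(jS+(k+1)\omega\big)\Big(S-\omega+\frac\tau k\big(jS+(k+1)\omega\big)\Big)\\
&=A_0S^2-A_1S\omega+A_2\omega^2.
\end{align*}
This is positive definite by \eqref{c2}. Now use $(S,N,\omega)$ as linear coordinates on $\mathbb R^3$ and complete the square in $\omega$:
$$F=A_2(\omega+c_1S+c_2N)^2+c_3S^2+c_4SN+c_5N^2.$$
Positivity on the two planes gives $c_3>0$ and $c_5>0$. We take $\lambda=c_4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Write $f=v^{1+j/k}$, so that $|\nabla f|^k$ is a constant multiple of $v^j|\nabla v|^k$.

For (i), fix a bounded time interval and regard the solution as defined on a large flat torus. Mollify $f(\cdot,0)$, add $1/i$, and solve the PME with the resulting data. Integrating \eqref{keyineq} shows that $\int|\nabla f|^k$ is nonincreasing for these smooth positive solutions. They are uniformly bounded, and their densities converge to $u$ in $L^1$ at every time. By lower semicontinuity, $\int|\nabla f(\cdot,t)|^k\le\int|\nabla f(\cdot,0)|^k$. Restarting the flow at an arbitrary time gives (i).

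For (ii), we may assume by Section \ref{solutions} that $v$ is smooth and positive. Let $0\le\eta\le1$ be a smooth cut-off function which equals $1$ on $Q_{3/4}$ and vanishes near the parabolic boundary of $Q_1$. Multiply \eqref{keyineq} by $\eta^{k+2}$ and integrate in $x$. By the bound on $W$ and the Cauchy-Schwarz inequality, the term $\int|W||\nabla\eta^{k+2}|$ is at most half of the good term plus $C\int\eta^k\mu|\nabla v|^2$. Since $v\le1$ we have $\mu|\nabla v|^2\le v^j|\nabla v|^k$, and so
\begin{align*}
\frac d{dt}\int\eta^{k+2}v^j|\nabla v|^k&\le-c\int\eta^{k+2}\mu S^2+C\int\eta^kv^j|\nabla v|^k\\
&=\int_{B_1}v^{j+k/2}\Big(C(\eta^2S)^{k/2}-c(\eta^2S)^{k/2+1}\Big)\le C.
\end{align*}
Hence $\int_{B_{3/4}}|\nabla f|^k\le C$ for all $t\in(-3/4,0)$. By Morrey's inequality,
\begin{equation}\label{holder}
|v(x,t)-v(y,t)|\le|f(x,t)-f(y,t)|^{k/(k+j)}\le C_0|x-y|^\ve\qquad\text{in }Q_{3/4}.
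\end{equation}

We now convert \eqref{holder} into derivative bounds. Fix $(x_0,t_0)\in Q_{1/2}$ and let $M=v(x_0,t_0)\le1$. Choose $\delta\in(0,1/4)$ with $C_0\delta^\ve\le1/10$, and put $\rho=\delta M^{1/\ve}$. The rescaled solution
$$\tilde v(y,s)=M^{-1}v(x_0+\rho y,\,t_0+\rho^2s/M)$$
is defined on $B_1\times[-1,0]$, where it satisfies $\tilde v(0,0)=1$ and $|\tilde v(y,s)-\tilde v(0,s)|\le1/10$.

Fix a nonnegative $\psi\in C_c^\infty(B_1)$ with integral $1$, and let $I(s)=\int\tilde v(y,s)^{1/a}\psi(y)\,dy$. Then $I(s)^a$ is within $1/10$ of $\tilde v(0,s)$. By \eqref{PME}, we have $|I'(s)|\le C$ whenever $\tilde v(0,s)\le2$. Going backward from $s=0$, it therefore takes a time at least $c$ for $\tilde v(0,s)$ to leave $[1/2,2]$. So $0.4\le\tilde v\le2.1$ on $B_1\times[-c,0]$. The equation is uniformly parabolic there, and interior estimates \cite{LSU} give $|\nabla\tilde v(0,0)|+|\tilde v_s(0,0)|\le C$. Scaling back,
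$$|\nabla v|\le Cv^{1-1/\ve},\qquad|v_t|\le Cv^{2-2/\ve}\qquad\text{at }(x_0,t_0),$$
which is (ii).
\end{proof}

\section{Admissible triples}\label{triples}

\subsection{Dimension two}

\begin{lemma}\label{two}
Let $n=2$ and $m>1$. There is an admissible triple with $(k-2)/(k+j)=\sqrt{2/(m+1)}$.
\end{lemma}

\begin{proof}
Put $\ve=\sqrt{2/(m+1)}\in(0,1)$, so that $a=2(1-\ve^2)/\ve^2$. Let
$$x_0=\frac{3\ve^2(1-\ve)}{8-5\ve},\qquad\text{so that}\quad1-\ve(1+x_0)=\frac{(1-\ve)^2(8+3\ve+3\ve^2)}{8-5\ve}>0.$$
For $0\le x\le x_0$, define
$$G=1-\ve^4,\qquad k=\frac2{1-\ve(1+x)},\qquad j=kx.$$
Then $k>2$ and $(k-2)/(k+j)=\ve$. Since $\tau=0$, both $A_0$ and $A_2$ are positive for $x>0$.

Condition \eqref{c1} says that $(1-2/k)^2<(G/a)(2-G/a)$, which is the same as
$$4x(2+x)<\ve^2(1-\ve^2)(3+\ve^2).$$
At $x=x_0$, the right side minus the left side equals
$$\frac{\ve^3(1-\ve)^2\big(72-65\ve+30\ve^2-25\ve^3\big)}{(8-5\ve)^2}>0.$$
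So \eqref{c1} holds for all $x\in[0,x_0]$.

At $x=0$ we have $A_1=(1+\ve)(1+\ve^2)(3-\ve)-2>0$. If $A_1$ vanishes at some $x\in(0,x_0]$, then that value of $x$ gives an admissible triple. We may therefore assume that $A_1>0$ at $x_0$, and it suffices to show that $A_1<2\sqrt{A_0A_2}$ there. Substituting $x=x_0$ gives
$$A_1=Lp,\qquad4A_0A_2=24L^2\ve^4q,\qquad L=\frac{k(1-\ve)}{2(8-5\ve)},$$
where
\begin{align*}
p&=-4+11\ve+12\ve^2+9\ve^3-18\ve^4+5\ve^5+6\ve^6+3\ve^7,\\
q&=32-20\ve-8\ve^2+9\ve^3+6\ve^4+\ve^5(15-18\ve+5\ve^2+3\ve^4).
\end{align*}
We must prove that $p<\ve^2\sqrt{24q}$.

\medskip
\noindent{\bf Case 1.} $q\ge24$. It is enough to note that
$$24\ve^2-p=(1-\ve)\big((4-7\ve+4\ve^2)+\ve^2(1-4\ve+14\ve^2)+9\ve^5+3\ve^6\big)>0,$$
since both quadratics have negative discriminant.

\medskip
\noindent{\bf Case 2.} $q<24$. The last term of $q$ is positive. Using $\ve^4\ge2\ve^3-\ve^2$ and then $\ve^3\ge2\ve^2-\ve$, we get
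$$q\ge32-41\ve+28\ve^2>50/3.$$
On $[50/3,24]$ the concave function $q\mapsto\sqrt{24q}$ lies above its chord, which is $(120+6q)/11$. Finally,
\begin{align*}
\ve^2(120+6q)-11p=(1-\ve)^2\big(&44-33\ve+70\ve^2-46\ve^3-12\ve^4\\
&+21\ve^5+24\ve^6+84\ve^7+36\ve^8+18\ve^9\big).
\end{align*}
This is positive on $(0,1)$, because $44>33$ and $70>46+12$.
\end{proof}

\subsection{Dimension three}

\begin{lemma}\label{three}
Let $n=3$ and $1<m\le3$. There is an admissible triple with $(k-3)/(k+j)=2/(m+1)$.
\end{lemma}

\begin{proof}
Here $\tau=1/2$ and $0<a\le2$. Write $h=4+8a+8a^2+3a^3$, and take
$$j=\frac2a,\qquad k=\frac{4+6a+3a^2}{a^2},\qquad G=\frac{a(4+6a+3a^2)}h.$$
Then $k>3$ and $(k-3)/(k+j)=2/(a+2)$. Substitution gives
$$A_0=\frac{2(a+2)^2}{ah},\qquad A_1=\frac4a,\qquad A_2=\frac{2(4+12a+19a^2+17a^3+10a^4+3a^5)}{ah}.$$
Hence
$$4A_0A_2-A_1^2=\frac{16a(a+1)^3(3a+4)}{h^2}>0,$$
which proves \eqref{c2}. The right side of \eqref{c1} minus the left side equals
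$$\frac{a+1}{h^2}\big(64+192a+256a^2+160a^3+32a^4-16a^5-21a^6-9a^7\big).$$
The polynomial in parentheses equals $256$ at $a=2$, and its quotient by $a^5$ is decreasing for $a>0$. It is therefore positive on $(0,2]$.
\end{proof}

\subsection{Particular values of $m$}\label{values}
The following triples are admissible. The entries $j,k,G$ are exact. We display both sides of \eqref{c1} and of the second inequality of \eqref{c2}, rounded to two decimals. In each case $A_0>0$.
$$\begin{array}{cc|ccc|c|c|c}
n&m&j&k&G&\text{\eqref{c1}}&\text{\eqref{c2}}&(k-n)/(k+j)\\ \hline
2&2&3.17&26&0.616&99.68<100&90.43<90.72&>0.822\\
2&3&1.2&10&0.801&143.76<144&11.90<12.24&>0.714\\
2&4&0.81&7&0.901&215.88<216&4.20<4.24&>0.640\\
3&2&2.15&14&0.564&37.26<37.34&19.33<20.02&>0.681
\end{array}$$

\section{An upper bound for the Graveleau exponent}\label{upper}

We bound $\ve^*$ by comparing the Graveleau solution, in the phase plane, with multiples of $|x|^\ve(1+t|x|^{\ve-2})_+$. This choice is suggested by the radial changes of dimension in \cite{ISV}, applied to the one-dimensional travelling wave.

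\begin{lemma}\label{Gbound}
Let $\ve\in(0,1)$, $\alpha=2-\ve$ and $\delta=2-2\ve$, and define
$$P(\zeta)=m(\ve+\delta\zeta)^2+a(n-2)(\ve+\delta\zeta)(1-\zeta)-a\alpha^2\zeta.$$
If $P(0)\ge P(1/2)\ge P(1)$, then $\ve^*(m,n)\le\ve$.
\end{lemma}

\begin{proof}
Note that $P(1)=\alpha^2$. Since $P$ has degree at most two, the hypothesis implies
\begin{equation}\label{Psign}
(2\zeta-1)\big(P(\zeta)-P(1/2)\big)\le0\qquad\text{for }\zeta\in[0,1].
\end{equation}
Put $\beta=1/\alpha^*$ and $V(s)=\varphi(-e^{-\alpha^*s})$, which is positive on an interval $(s_0,\infty)$. Let $\kappa=2+V'/V$. Substituting \eqref{g} into \eqref{PME2} gives
\begin{equation}\label{ode}
V'=(\kappa-2)V,\qquad a\kappa'=\frac{1+\beta(\kappa-2)}V-m\kappa^2-a(n-2)\kappa.
\end{equation}
By the properties of $\varphi$, we have $V\to0$ and $\kappa\to\ve^*$ as $s\to\infty$. As $s\to s_0$, we have $\kappa\to\infty$ and $\kappa V\to\ell:=V'(s_0)>0$. In fact $\ell=\beta$. Indeed, \eqref{ode} gives $aV(\kappa V)'\to\ell(\beta-\ell)$, and $1/V$ is not integrable near $s_0$.

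Suppose that $\ve^*>\ve$, so that $\beta\alpha>1$. By \eqref{ode}, $\kappa'<0$ wherever $\kappa=\ve$. In view of the limits of $\kappa$, this forces $\kappa>\ve$ on all of $(s_0,\infty)$. We can therefore define $\zeta(s)\in(0,1)$ and $Z(s)>0$ by
$$\kappa=\frac{\ve+\delta\zeta}{1-\zeta},\qquad V=Z\zeta(1-\zeta).$$
Then $\kappa-2=\alpha(2\zeta-1)/(1-\zeta)$ and $\kappa'=\alpha\zeta'/(1-\zeta)^2$, and \eqref{ode} becomes
$$\frac{Z'}Z=\frac{(2\zeta-1)(\zeta'+\alpha\zeta)}{\zeta(1-\zeta)},\qquad a\alpha(\zeta'+\alpha\zeta)=\frac{\zeta+(\beta\alpha-1)(2\zeta-1)}{\zeta Z}-P(\zeta).$$
Combining these and using \eqref{Psign},
\begin{align*}
a\alpha\zeta(1-\zeta)Z'&=(2\zeta-1)\big(1-ZP(\zeta)\big)+(\beta\alpha-1)\frac{(2\zeta-1)^2}\zeta\\
&\ge(2\zeta-1)\big(1-ZP(1/2)\big).
\end{align*}
Thus $E=ZP(1/2)-1$ satisfies $E'\ge\chi E$ for a continuous function $\chi$ on $(s_0,\infty)$. As $s\to s_0$ we have $\zeta\to1$ and
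$$Z=\frac{\kappa V}{\zeta(\ve+\delta\zeta)}\to\frac\beta\alpha>\frac1{\alpha^2}\ge\frac1{P(1/2)}.$$
So $E$ is positive near $s_0$, and hence everywhere. But as $s\to\infty$, $\zeta$ tends to a limit in $(0,1)$ and $V\to0$. Then $Z\to0$ and $E\to-1$, a contradiction.
\end{proof}

\section{The optimal exponent in two and three dimensions}\label{final}

\begin{proof}[Proof of Theorem \ref{plane} and of the bounds \eqref{table}]
The lower bounds follow from Theorem \ref{general}, together with Lemma \ref{two} and Section \ref{values}.

For the upper bounds, the polynomial of Lemma \ref{Gbound} satisfies
$$P''=2\delta\big(m\delta-a(n-2)\big),\qquad P'(3/4)=(m+1)\alpha^2-(na+2).$$
Choose $\alpha=\sqrt{(na+2)/(m+1)}$. Then $P'(3/4)=0$, so $P(1/2)=P(1)$. If $n=2$ then $P$ is convex. The same is true if $n=3$ and $m=2$, since then $\delta=2(\sqrt{5/3}-1)>1/2$. In these cases $P(0)\ge P(1/2)$, and Lemma \ref{Gbound} gives
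$$\ve^*(m,n)\le2-\sqrt{\frac{n(m-1)+2}{m+1}}.$$
This yields all of the stated upper bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{space}]
Let $\ve=2/(m+1)$. By Lemma \ref{three} and Theorem \ref{general}, $\ve$ is valid for $n=3$. Adding dummy variables shows that it is valid for $n\le3$.

Now let $n\ge4$. In the notation of Lemma \ref{Gbound} we have $\alpha=m\ve$ and $\delta=a\ve$, and $P$ simplifies to
$$P(\zeta)=\alpha^2+a\ve(n-2-\alpha)(1+a\zeta)(1-\zeta).$$
Here $n-2-\alpha>0$. At $\zeta=0,\frac12,1$ the product $(1+a\zeta)(1-\zeta)$ takes the values $1$, $(a+2)/4$ and $0$. Since $a<2$, we get $P(0)>P(1/2)>P(1)$. These strict inequalities persist when $\ve$ is decreased slightly, so Lemma \ref{Gbound} gives $\ve^*(m,n)<2/(m+1)$. By Section \ref{Grav}, the exponent $2/(m+1)$ is not valid.
\end{proof}

\end{document}
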